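\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{introthm}{Theorem}
\newtheorem*{introcor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ad}{\mathbb A}
\newcommand{\BB}{\mathbf B}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
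\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\diag}{diag}

\title{Non-ordinary $p$-adic spinor $L$-functions\\ of Siegel cusp forms of degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $p$-adic spinor $L$-function is attached to every Siegel cusp eigenform of degree three and level one, for every odd prime $p$ and with no condition on the slope. It interpolates all critical values and has the growth conjectured by Panchishkin. Forms of odd squarefree level and twists of odd conductor are also treated.
\end{abstract}

\section{Introduction}

In \cite{Pa}, Panchishkin spelled out what the conjecture of Coates and Perrin-Riou \cite{CPR}, extended to non-ordinary primes, predicts for the spinor $L$-function of a Siegel cusp form of degree three. In degree one the non-ordinary $p$-adic $L$-functions are due to Amice--V\'elu and Vishik (\cite{AV}, \cite{Vi}). In degree two, ordinary ones were constructed in \cite{LPSZ}.

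Let $F\in S_k(Sp_6(\ZZ))$ be a Hecke eigenform with algebraic Fourier coefficients. Its Satake parameters $\alpha_0,\dots,\alpha_3$ at a prime $\ell$ are defined up to the Weyl group and normalized by $\alpha_0^2\alpha_1\alpha_2\alpha_3=\ell^{3k-6}$. We call the eight numbers $\alpha_0\prod_{i\in I}\alpha_i$, $I\subset\{1,2,3\}$, the \emph{roots} of $F$ at $\ell$. For a primitive Dirichlet character $\chi$ we put
\begin{gather*}
L(s,F,\chi)=\prod_\ell\ \prod_{\beta\text{ root at }\ell}(1-\chi(\ell)\beta\ell^{-s})^{-1},\\
L_\infty(s)=\Gamma_\CC(s)\Gamma_\CC(s-k+1)\Gamma_\CC(s-k+2)\Gamma_\CC(s-k+3),
\end{gather*}
where $\Gamma_\CC(s)=2(2\pi)^{-s}\Gamma(s)$. The critical integers are $k\le m\le 2k-5$. Let $\alpha$ be a root at $p$ of least valuation. The conjecture asks for a $p$-adic $L$-function which is bounded if $\ord_p\alpha=0$, and is $o(\log^{[2\ord_p\alpha]+1})$ in general.

Pollack \cite{Po} found an integral representation of $L(s,F)$. Eischen, Rosso and Shah \cite{ERS} used it to prove algebraicity for real characters $\chi$ at the critical points to the right of the centre, except the first three. They left $p$-adic interpolation open, and singled out the Euler factor at $p$ as the obstacle, because the integral unfolds to a model that is not unique. The spinor lift to $GL_8$ of Chenevier and Gan \cite{CG} is of orthogonal type, so the constructions based on Shalika models do not apply to it. We prove the conjecture for all odd $p$.

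\begin{introthm}
Let $p$ be an odd prime and let $\alpha_0,\dots,\alpha_3$ be any choice of Satake parameters of $F$ at $p$. Put $\alpha=\beta_0=\alpha_0$ and $\beta_i=\alpha_0\alpha_i$ for $i=1,2,3$. There is a distribution $\mu$ on $\ZZ_p^\times$ of order $2\ord_p\alpha$ such that
\[
\int\chi(x)x^m\,d\mu=e_p(\chi,m)\,\frac{L_\infty(m)L(m,F,\overline\chi)}{\langle F,F\rangle}
\]
for all $k\le m\le 2k-5$ and all $\chi$ of conductor $p^n$, $n\ge0$. Here $\cG(\chi)$ being the Gauss sum,
\[
e_p(\chi,m)=\begin{cases}
\cG(\chi)^4\,(p^{4m-3k+2}\alpha^{-2})^n & (n\ge1),\\[1mm]
\prod_{i=0}^3(1-p^{m-1}\beta_i^{-1})(1-p^{3k-6-m}\beta_i^{-1}) & (n=0).
\end{cases}
\]
If $2\ord_p\alpha<k-4$, these properties determine $\mu$.
\end{introthm}

A distribution of order $\rho$ has Mellin transform $O(\log^\rho)$, and one of order $0$ is a bounded measure. The Theorem is deduced from Theorem \ref{main}, which allows odd squarefree level and tame twists. We do not treat $p=2$.

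We restrict a $p$-depleted Eisenstein series on a quaternion unitary group to $GSp_6$ and apply an eigenfunctional of $U(p)$. The essential step is the local integral at $p$ (\S\ref{atp}). In place of uniqueness of the model we use the Hecke algebra of the Siegel Levi subgroup. The passage from an eigenfunctional to a distribution is Panchishkin's method (\cite{CP}, \cite{BP}), and the section at $p$ is modelled on those of \cite{BS} and \cite{Liu}.

\begin{introcor}
{\rm(1)} If $2\ord_p\alpha<k-4$, then $\int\phi(x)\,d\mu=\int x^{3k-5}\phi(x^{-1})\,d\mu$ for every locally analytic function $\phi$ on $\ZZ_p^\times$.

{\rm(2)} For every odd $p$, the numbers
\[
\cG(\chi)^4\,p^{n(4m-3k+2)}\,L_\infty(m)L(m,F,\overline\chi)/\langle F,F\rangle ,
\]
with $m$ critical and $\chi$ of conductor $p^n>1$, are $p$-adically bounded.
\end{introcor}

\noindent{\sc Notation.}
We fix embeddings of $\overline\QQ$ in $\CC$ and $\CC_p$, with $\ord_pp=1$. We put $\ee(x)=e^{2\pi ix}$, and $\cG(\chi)=\sum_{a\bmod c}\chi(a)\ee(a/c)$ for $\chi$ of conductor $c$. Let $\psi$ be the character of $\Ad/\QQ$ with $\psi_\infty=\ee$. The weight $k=2r$ is even and at least $8$, which is automatic in level one. Let $\Lambda_3$ be the set of half-integral symmetric matrices of degree $3$. For a $3\times3$ matrix $X$ and $h\in GL_3$ we put
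\[
X^h=\det(h)\,h^{-1}X\,{}^th^{-1}.
\]
This is a right action, and $X^{x1_3}=xX$. Let $G=GSp_6$, with similitude $\nu$ and centre $Z_G$. In blocks of degree $3$ we put
\[
n(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\quad
\bar n(X)=\begin{pmatrix}1&0\\X&1\end{pmatrix},\quad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
$m(h)=\diag(\det(h)\,{}^th^{-1},h)$ and $t(x)=\diag(x1_3,1_3)$. Then
\begin{equation}\label{rel}
\bar n(X)m(h)=m(h)\bar n(X^h),\quad \bar n(X)w=wn(-X),\quad t(x)\in m(x1_3)Z_G .
\end{equation}
For $\delta\in GL_3(\QQ)$ we denote by $[\delta]$ a set of representatives of $SL_3(\ZZ)\delta SL_3(\ZZ)/SL_3(\ZZ)$.

Let $K_0(R)$ be the subgroup of $G(\widehat\ZZ)$ with lower left block divisible by $R$. A form $f$ of weight $k$ on $\Gamma_0(R)$ defines a function $\Phi_f$ on $Z_G(\Ad)G(\QQ)\backslash G(\Ad)/K_0(R)$ in the usual way. Group elements act on such functions by right translation. The Petersson product is taken with the measure $\det(Y)^{-4}dXdY$, where $Z=X+iY$, and is divided by the index of $\Gamma_0(R)$.

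\section{Siegel modular forms and quaternion Eisenstein series}

\subsection{Refined eigenforms}

Let $N>1$ be odd and squarefree. For a prime $\ell\mid N$ put $\delta_i=\diag(\ell1_i,1_{3-i})$, and let $\sigma_i$ be the elementary symmetric polynomials. Let $f=\sum a(T)\ee(\tr TZ)$ be a non-zero element of $S_k(\Gamma_0(N))$ with algebraic coefficients. We call $f$ a \emph{refined eigenform} if it is a Hecke eigenform at the primes not dividing $N$, and if for each $\ell\mid N$ there are non-zero numbers $\beta_i=\beta_{\ell,i}$ with
\begin{equation}\label{refined}
\begin{gathered}
a(\ell T)=\beta_0\,a(T)\qquad(T\in\Lambda_3),\\
\ell^{i(k-3)+i(i-1)/2}\sum_{\delta\in[\delta_i]}a(T^\delta)=\sigma_i(\beta_1,\beta_2,\beta_3)\,a(T)\qquad(T\in\ell\Lambda_3,\ 1\le i\le3).
\end{gathered}
\end{equation}
The case $i=3$ says that $\beta_1\beta_2\beta_3=\ell^{3k-6}\beta_0$. A superscript $(N)$ on an $L$-function means that the Euler factors at the primes dividing $N$ are removed.

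\begin{lemma}\label{refine}
Let $F$ be an eigenform of level one and let $p$ be an odd prime.

{\rm(1)} For some choice of Satake parameters at $p$, there is a refined eigenform of level $p$ which has the eigenvalues of $F$ away from $p$, and has $\beta_0=\alpha_0$ and $\beta_i=\alpha_0\alpha_i$.

{\rm(2)} The same holds for every choice with $2\ord_p\alpha_0<k-4$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the irreducible spherical representation of $G(\QQ_p)$ generated by $\Phi_F$, and let $M$ be the Siegel Levi subgroup. Consider the maps sending $a(T)$ to
\[
a(pT),\qquad \sum_{\delta\in[\delta_1]}a(pT^\delta),\qquad \sum_{\delta\in[\delta_2]}a(T^\delta).
\]
They are multiples of the commuting operators on $\Pi^{K_0(p)}$ attached to dominant elements of $M$. The space $\Pi^{K_0(p)}$ maps onto the $M(\ZZ_p)$-invariants of the Jacquet module, where these operators become Hecke operators of $M$ (cf.\ \cite{Ca}).

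Suppose that $\Pi$ embeds in the unramified principal series with parameters $(\alpha_0,\dots,\alpha_3)$. By Frobenius reciprocity the corresponding system of eigenvalues occurs in $\Pi^{K_0(p)}$, hence on a form with algebraic coefficients. Now $T(p)$ sends $a(T)$ to
\[
a(pT)+p^{k-3}\sum_{\delta\in[\delta_1]}a(T^\delta)+p^{2k-5}\sum_{\delta\in[\delta_1^{-1}]}a(T^\delta)+p^{3k-6}a(p^{-1}T),
\]
and the Satake images of the four terms are $\alpha_0\sigma_i(\alpha_1,\alpha_2,\alpha_3)$, $0\le i\le3$. Since we may take $[\delta_2]=p[\delta_1^{-1}]$, this gives \eqref{refined}. As $\Pi$ embeds in some principal series, (1) follows.

For (2), recall that the Newton polygon of the roots lies above the Hodge polygon \cite{La}, whose first two slopes are $0$ and $k-3$. Hence the seven roots other than $\alpha_0$ have valuation at least $k-3-\ord_p\alpha_0>1+\ord_p\alpha_0$. So none of the numbers $\alpha_i$ and $\alpha_i\alpha_j$ ($1\le i,j\le3$, $i\ne j$) equals $p^{\pm1}$. By Kato's criterion \cite{Ka}, for a split group with connected centre the spherical vector generates an unramified principal series when the numerator of Macdonald's $c$-function is non-zero. We have just shown that the factors for the roots of $G$ outside $M$ are non-zero. Those for the roots of $M$ are non-zero once $\alpha_1,\alpha_2,\alpha_3$ are suitably ordered by absolute value. Applying this to the contragredient, we get the required embedding.
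\end{proof}

From now on we fix a refined eigenform $f$ of level $N$ and put $\Phi=\Phi_f$. If $h\in GL_3(\ZZ[1/\ell])$ and $\det h>0$, then the translate of $\Phi$ by $m(h)\in G(\QQ_\ell)$ corresponds to the form with Fourier coefficients
\begin{equation}\label{translate}
(\det h)^{-r}a(T^h).
\end{equation}

\subsection{Nearly holomorphic forms}

Let $\cN(R)$ be the space of nearly holomorphic modular forms of weight $k$ on $\Gamma_0(R)$ with an expansion
\[
f'=\sum_S c_S\bigl((\pi Y)^{-1}\bigr)\,\ee(\tr SZ),
\]
where the $c_S$ are polynomials over $\overline\QQ$ of degree at most $3(k-5)$. This space has finite dimension over $\overline\QQ$ (\cite[\S14]{Sh2}). We put $c(f',S)=c_S(0)$. For $\ell\mid R$ the operator
\[
f'|U(\ell)=\ell^{-6}\sum_{S\bmod\ell}f'\bigl((Z+S)/\ell\bigr)
\]
preserves $\cN(R)$ and satisfies $c(f'|U(\ell),S)=c(f',\ell S)$. It maps $\cN(R)$ into $\cN(R/\ell)$ if $\ell^2\mid R$. The next lemma is known (cf.\ \cite{Liu}); we include a direct proof.

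\begin{lemma}\label{inj}
If $f'\in\cN(R)$ and $c(f',S)=0$ for all $S$, then $f'=0$.
\end{lemma}

\begin{proof}
Write $f'(Z)=P(Z,(Z-\overline Z)^{-1})$, where $P(Z,V)$ is holomorphic in $Z$ and polynomial in $V\in\Sym_3(\CC)$. This expression is unique. So for $\gamma=\bar n(C)\in\Gamma_0(R)$ and $A=CZ+1$ we have
\[
P(\gamma Z,\,AV\,{}^t\!A-AC)=\det(A)^kP(Z,V)\quad\text{for all }V.
\]
By hypothesis $P(\,\cdot\,,0)=0$. Hence $P(Z,V)=0$ for $V=(Z+C^{-1})^{-1}$ and every invertible $C\in R\,\Sym_3(\ZZ)$. These points are Zariski dense.
\end{proof}

Let $\iota=t(-1)\in G(\RR)$ and put
\[
(\Phi_1,\Phi_2)=\int_{Z_G(\Ad)G(\QQ)\backslash G(\Ad)}\Phi_1(g\iota)\Phi_2(g)\,dg .
\]
We normalize $dg$ so that $(\Phi_{f_1},\Phi_{f_2})=\langle f_1,f_2^c\rangle$, where $f_2^c(Z)=\overline{f_2(-\overline Z)}$. Let $N\mid R\mid N^\infty$. Let $\omega_R\in G(\Ad)$ be equal to $wt(R)$ at the primes dividing $N$ and to $1$ elsewhere. Put $b_\ell=\ell^{-3r}\beta_{\ell,0}$ and $b(R)=\prod_{\ell\mid N}b_\ell^{\ord_\ell R}$. For a smooth form $f'$ of weight $k$ and moderate growth on $\Gamma_0(R)$, define
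\[
\lambda(f')=b(R)^{-1}(\Phi_{f'},\omega_R\Phi).
\]

\begin{lemma}\label{lambda}
The number $\lambda(f')$ does not depend on $R$, and $\lambda(f'|U(\ell))=\beta_{\ell,0}\lambda(f')$ for $\ell\mid N$. If $f'\in\cN(R)$, then $\lambda(f')/\langle f,f\rangle$ is algebraic.
\end{lemma}

\begin{proof}
The operator $\ell^{-3r}U(\ell)$ corresponds to $\mathbf U=\int_{\Sym_3(\ZZ_\ell)}n(S)t(\ell)\,dS$, so $\mathbf U\Phi=b_\ell\Phi$. Since $\omega_R$ normalizes $K_0(R)$, both $\omega_R\Phi$ and $\omega_R^{-1}\Phi_{f'}$ are fixed by $n(\Sym_3(\ZZ_\ell))$. Therefore
\[
(\mathbf U\Phi_{f'},\omega_R\Phi)=(\Phi_{f'},\omega_{\ell R}\Phi)=(\Phi_{f'},\omega_R\mathbf U\Phi)=b_\ell(\Phi_{f'},\omega_R\Phi).
\]
This gives the first two assertions. The last one is a case of the following theorem (\cite[\S28]{Sh2}, see also \cite{Ga}). If $f_1$ and $f_2\neq0$ are cusp forms of weight $k\ge8$ with algebraic coefficients and the same Hecke eigenvalues at almost all primes, then $\langle f',f_1\rangle/\langle f_2,f_2\rangle$ is algebraic for $f'\in\cN(R)$.
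\end{proof}

\subsection{Ternary forms and quaternion orders}

We use a theorem of Anamby and Das \cite{AD}, which extends one of B\"ocherer and Das \cite{BD}. Let $N$ be odd, and suppose that a form in $S_k(\Gamma_0(N))$ has a non-zero coefficient at a matrix whose last diagonal entry is prime to $N$. Then for infinitely many odd primes $q$ it has a non-zero coefficient at a matrix $T$ with $4\det T=q$.

By \eqref{refined}, $f$ has a non-zero coefficient at some $T$ lying in no $\ell\Lambda_3$ with $\ell\mid N$. Such a $T$ primitively represents an integer prime to $N$, so the theorem applies. We fix $T_0>0$ with
\[
a(T_0)\ne0,\qquad 4\det T_0=q,\qquad q\text{ prime},\quad q\nmid 2N.
\]

Let $e_1,e_2,e_3$ be the standard generators of the Clifford algebra of $T_0$. Its even part $\cO$ has the $\ZZ$-basis $1$, $v_1=e_2e_3$, $v_2=e_3e_1$, $v_3=e_1e_2$. It is an order of reduced discriminant $q$ in a definite quaternion algebra $\BB$. Hence it is maximal, and $q$ is the only prime ramified in $\BB$.

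Let $J$ be the space of Hermitian matrices of degree $3$ over $\BB$. It carries the form $(X,X')=\frac12\tr(XX'+X'X)$ and the cubic norm $\Nm$, for which $\Nm^2=\Nrd$ and $\Nm(1_3)=1$. Let $J(\cO)=J\cap M_3(\cO)$ and let $J^\vee$ be its dual lattice. For $T\in J^\vee$, the number $D(T)=q\Nm(T)$ is an integer.

The matrix $\Omega=(e_ie_j)\in J(\cO)$ has rank one, and
\begin{equation}\label{Omega}
\Omega S\Omega=\tr(T_0S)\,\Omega\qquad(S\in\Sym_3).
\end{equation}
For $h\in M_3(\QQ)$, let $\Xi(h)\in J$ have zero diagonal, and let its entries in the places $(2,3),(3,1),(1,2)$ be the pure parts of $(v_1,v_2,v_3)h$. Then $J=\Sym_3(\QQ)\perp\Xi(M_3(\QQ))$. We write $\operatorname{Re}$ for the first projection. We have $\Xi(h')^h=\Xi(h'h)$ and $\Omega^h=T_0^h+\Xi(h)$. Moreover
\begin{equation}\label{Xi}
\Nm\Xi(h)=\tfrac q2\det h,\qquad (\Xi(h'),\Xi(h))=\tr({}^th'Qh),\qquad \det Q=\tfrac{q^2}2,
\end{equation}
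where $Q$ is twice the adjugate of $T_0$. These formulas are checked by diagonalizing $T_0$ over $\QQ$. For $\ell\mid N$ the lattice $J(\cO_\ell)=\Sym_3(\ZZ_\ell)\perp\Xi(M_3(\ZZ_\ell))$ is thus self-dual. By \cite[\S3]{Po},
\begin{equation}\label{AIT}
\Omega^h\in J(\cO)\iff h\in M_3(\ZZ)\text{ and }T_0^h\in\Lambda_3 .
\end{equation}

The following identity is due to Evdokimov \cite{Ev} and Pollack \cite[\S4]{Po}. It involves only the Hecke operators at primes not dividing the level; for level $N$ see \cite{ERS}.

\begin{proposition}\label{Dirichlet}
As Dirichlet series,
\[
\sum_{d,h}\frac{a(d\,T_0^h)}{d^{s}(\det h)^{s-k+3}}
=\frac{a(T_0)\,L^{(N)}(s,f)}{\zeta^{(N)}(2s-3k+6)\,\zeta^{(Nq)}(2s-3k+8)} .
\]
The sum is over $d\ge1$ and $h\in M_3(\ZZ)/SL_3(\ZZ)$ with $\det h>0$, $T_0^h\in\Lambda_3$ and $(d\det h,N)=1$.
\end{proposition}

\subsection{Eisenstein series}

Let $H=\{g\in GL_6(\BB)\mid gwg^*=\nu(g)w\}$. This group contains $G$. Let $P_H$ be its upper triangular Siegel parabolic subgroup. Sending $g$ to the span of its lower rows $(C\ D)$ identifies $P_H(\QQ)\backslash H(\QQ)$ with the set of maximal isotropic left subspaces of $\BB^6$.

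Let $\chi=\prod_{\ell\mid N}\chi_\ell$ be a primitive character whose conductor divides a power of $N$. Put
\[
u=s-3r+5 .
\]
Let $\eta$ be the idele class character with $\eta_\ell(\ell)=\overline\chi(\ell)\ell^{-u}$ for $\ell\nmid N$. Then $\eta_\infty(x)=\chi(\operatorname{sgn}x)|x|^u$. For $\ell\mid N$ we have $\eta_\ell=\chi_\ell$ on $\ZZ_\ell^\times$, and $\eta_\ell(\ell)=\overline\chi^{(\ell)}(\ell)\ell^{-u}$ with $\chi^{(\ell)}=\prod_{\ell'\ne\ell}\chi_{\ell'}$.

We define a function $\ff=\prod\ff_v$ on $H(\Ad)$ satisfying
\[
\ff(g_1g)=\eta\bigl(\nu(g_1)^3/\Nrd D\bigr)\ff(g)\qquad\text{for }g_1=\begin{pmatrix}*&*\\0&D\end{pmatrix}\in P_H(\Ad).
\]
For $\ell\nmid N$, let $\ff_\ell$ be equal to $1$ on $H(\QQ_\ell)\cap GL_6(\cO_\ell)$. At the real place let
\[
\ff_\infty(g)=\eta_\infty(\nu(g))^3\,\Nrd(Ci+D)^{-r}\,|\Nrd(Ci+D)|^{r-u}.
\]
Let $\ell\mid N$. For a Schwartz function $\varphi$ on $J\otimes\QQ_\ell$, let $\ff_\varphi$ be the section supported on the big cell with $\ff_\varphi(wn(X))=\varphi(X)$. We take $\ff_\ell=\ff_{\varphi_\ell}$, where
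\[
\int\varphi_\ell(X)\psi(-(T,X))\,dX=\begin{cases}\chi_\ell(\Nm T)&\text{if }T\in J(\cO_\ell),\ \Nm T\in\ZZ_\ell^\times,\\0&\text{otherwise.}\end{cases}
\]

Suppose that $\chi_\ell$ is defined modulo $\ell^n$ with $n\ge1$. Then $\ff_\ell$ is fixed by the $\ell$-component of $K_0(\ell^{2n})$. Indeed, invariance under the integral points of the Siegel parabolic subgroup is read off from the Fourier transform. Next, $\varphi_\ell$ is supported on $\ell^{-n}J(\cO_\ell)$. For $X$ in this lattice and $C\in\ell^{2n}\Sym_3(\ZZ_\ell)$, the lower rows of $wn(X)\bar n(C)$ are $(1+XC\ \ X)$. Here $1+XC\equiv1\pmod{\ell^n}$ and $(1+XC)^{-1}X\equiv X\pmod{J(\cO_\ell)}$, which gives invariance under $\bar n(C)$.

The series $\sum_{\gamma\in P_H(\QQ)\backslash H(\QQ)}\ff(\gamma g)$ converges for $\operatorname{Re}u>5$ and continues meromorphically, with moderate growth. Its restriction to $G(\Ad)$ is $\Phi_E$ for a form $E=E(\chi,s)$ of weight $k$ on $\Gamma_0(R_\chi^2)$, where $R_\chi$ is the least common multiple of $N$ and the conductor of $\chi$. We put
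\begin{align*}
\mathcal D(s)&=L^{(N)}(2u,\overline\chi^2)\,L^{(Nq)}(2u-2,\overline\chi^2)\,L^{(N)}(2u-4,\overline\chi^2),\\
\mathcal C(s)&=(8q)^{s-k}(2\pi)^{-3(s-k+3)}\,\Gamma(s-k+1)\Gamma(s-k+3)\Gamma(s-k+5),\\
E^*(\chi,s)&=\chi(q)\,\mathcal C(s)\mathcal D(s)E(\chi,s).
\end{align*}

\subsection{$p$-adic distributions}

Let $\cP$ be the span of the functions $\chi(x)x^m$ on $\ZZ_p^\times$, with $\chi$ of finite order and $k\le m\le2k-5$. These functions form a basis. The space $\cP$ is also spanned by
\[
\phi_{a,n,j}=x^k(x-a)^j\one_{a+p^n\ZZ_p}\qquad(a\in\ZZ,\ p\nmid a,\ n\ge1,\ 0\le j\le k-5).
\]
We say that a linear form $\mu$ on $\cP$ has \emph{order $\rho\ge0$} if $|\mu(\phi_{a,n,j})|_p\ll p^{n(\rho-j)}$. A \emph{distribution of order $\rho$} is a continuous linear form on the space $\mathcal C^\rho$ of \cite{Co}.

\begin{lemma}\label{dist}
Let $\mu$ be a linear form of order $\rho$ on $\cP$.

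{\rm(1)} It extends to a distribution of order $\rho$, and the extension is unique if $\rho<k-4$.

{\rm(2)} Let $\gamma\in\CC_p^\times$ and suppose that $\rho'=\rho-\ord_p\gamma\ge k-4$. Let $\mu'$ be a linear form on $\cP$ such that $\mu'(\chi x^m)=\gamma^n\mu(\chi x^m)$ whenever $\chi$ has conductor $p^n>1$. Then $\mu'$ has order $\rho'$.
\end{lemma}

\begin{proof}
(1) After division by $x^k$, the space $\cP$ consists of the locally polynomial functions of degree at most $k-5$. For $\rho<k-4$ the assertion is the theorem of Amice--V\'elu and Vishik (\cite[\S II.3]{Co}). For $\rho\ge k-4$, this space is spanned by a part of the wavelet basis of $\mathcal C^\rho$ (\cite[\S I.5]{Co}), on which $\mu$ is bounded. We extend $\mu$ by zero on the rest of the basis.

(2) For $1\le i\le n$, the component of $\phi_{a,n,j}$ of conductor dividing $p^i$ is $p^{i-n}\phi_{a,i,j}$. So for $i\ge2$ the value of $\mu'$ on the component of conductor exactly $p^i$ is $O(p^{n+i(\rho'-j-1)})$. Its value on the component of conductor dividing $p$ is $O(p^n)$. Since $\rho'-j-1\ge0$, all these values are $O(p^{n(\rho'-j)})$.
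\end{proof}

\section{Main result}

\subsection{Statement of the main theorem}

For $\ell\mid N$, let $\ell^n$ be the conductor of $\chi_\ell$ and put $z_{\ell,i}=\overline\chi^{(\ell)}(\ell)\beta_{\ell,i}\ell^{-s}$. Define
\[
\epsilon_\ell(z)=\begin{cases}\cG(\chi_\ell)(\ell z)^{-n}&(n\ge1),\\[1mm] \dfrac{1-(\ell z)^{-1}}{1-z}&(n=0),\end{cases}
\qquad \cE_\ell(\chi,s)=\prod_{i=0}^3\epsilon_\ell(z_{\ell,i}),
\]
and
\[
\cL(f,\chi,s)=\prod_{\ell\mid N}\cE_\ell(\chi,s)\cdot\frac{L_\infty(s)L^{(N)}(s,f,\overline\chi)}{\langle f,f\rangle}.
\]

\begin{theorem}\label{main}
Let $f$ be a refined eigenform of weight $k\ge8$ and odd squarefree level $N$. Then $\cL(f,\chi,s)$ is holomorphic at the integers $k\le m\le2k-5$ and takes algebraic values there.

Let $p\mid N$ and $\alpha=\beta_{p,0}$. Let $\chi_0$ be a primitive character whose conductor divides a power of $N/p$. There is a distribution $\mu$ on $\ZZ_p^\times$ of order $2\ord_p\alpha$ such that
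\[
\int\chi_p(x)x^m\,d\mu=\cL(f,\chi_0\chi_p,m)
\]
for all these $m$ and all $\chi_p$ of $p$-power conductor. It is unique if $2\ord_p\alpha<k-4$.
\end{theorem}

We compute the Fourier coefficients of $E^*$ and the value $\lambda(E^*)$, and then compare the two. Below, $c_0,c_1,\dots$ denote non-zero algebraic numbers independent of $\chi$ and $s$.

\subsection{Computation of the Fourier coefficients of $E^*$}

For $X\in J\otimes\QQ_\ell$, define $e(X)$ by $[\cO_\ell^3+X\cO_\ell^3:\cO_\ell^3]=\ell^{4e(X)}$. For $\ell\nmid N$ we have $\ff_\ell(wn(X))=\eta_\ell(\ell)^{2e(X)}$. For $T\in J^\vee$ with $D(T)\ne0$, the Siegel series has the form (\cite{Fe}, \cite{Ya})
\[
\sum_{X\bmod J(\cO_\ell)}\psi(-(T,X))\,y^{e(X)}
=P_\ell(T,y)\cdot\begin{cases}(1-y)(1-\ell^2y)(1-\ell^4y)&(\ell\ne q),\\(1-y)(1-\ell^4y)&(\ell=q).\end{cases}
\]
Here $P_\ell(T,y)\in\ZZ[y]$ has constant term $1$ and degree $\ord_\ell D(T)$, and
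\begin{equation}\label{SFE}
P_\ell(T,y)=(\ell^5y)^{\ord_\ell D(T)}P_\ell(T,\ell^{-10}y^{-1}).
\end{equation}

\begin{proposition}\label{FC}
Let $k\le m\le2k-5$. Then $E^*(\chi,s)$ is holomorphic at $s=m$, its value lies in $\cN(R_\chi^2)$, and
\[
c(E^*(\chi,m),S)=c_0\sum_T\chi(D(T))\,D(T)^{m-k}\prod_{\ell\mid D(T)}P_\ell\bigl(T,\overline\chi(\ell)^2\ell^{3k-10-2m}\bigr).
\]
The sum is over the finitely many $T\in J^\vee$ with $T>0$, $\operatorname{Re}T=S$ and $(D(T),N)=1$.
\end{proposition}

\begin{proof}
Since $N>1$, only the cosets of the elements $wn(X')$, $X'\in J$, contribute to $E(Z)$. Poisson summation gives
\[
\mathcal D(s)E(Z)=c_1\sum_{T}\chi(\Nm T)\prod_{\ell\mid D(T)}P_\ell(T,\overline\chi(\ell)^2\ell^{-2u})\,\det(Y)^{b}\,\xi(Y,T;a,b)\,\ee((T,X)).
\]
Here $a=u+r=s-k+5$, $b=u-r=s-2k+5$, and
\[
\xi(Y,T;a,b)=\int_{J\otimes\RR}\Nm(Y-iX')^{-a}\Nm(Y+iX')^{-b}\,\ee(-(T,X'))\,dX'.
\]
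The sum is over $T\in J^\vee$ with $(D(T),N)=1$, so every $T$ is non-degenerate.

By Shimura \cite[\S4]{Sh1}, for such $T$ the function $\xi$ is entire in $(a,b)$ and decays exponentially in $T$, locally uniformly in $(a,b)$. If $T$ is not positive definite, it is $\Gamma(b)^{-1}$ times an entire function. The products of the $P_\ell$ grow polynomially in $D(T)$. So the series is entire in $s$. At $s=m$ we have $b\le0$, and only the terms with $T>0$ survive.

Let $T>0$ and put $\Gamma_J(a)=\pi^6\Gamma(a)\Gamma(a-2)\Gamma(a-4)$. For large $\operatorname{Re}b$ we have (\cite[\S1]{Sh1})
\[
\xi=\frac{c_2(2\pi)^{3(a+b)}}{\Gamma_J(a)\Gamma_J(b)}\int_{V>0}e^{-2\pi(Y,\,T+2V)}\Nm(T+V)^{a-5}\Nm(V)^{b-5}\,dV .
\]
When $a-5=m-k$, the function $\Nm(T+V)^{a-5}$ is a polynomial. The gamma integral of the cone then gives
\[
\xi=c_3\,\frac{(2\pi)^{3a}\,8^{-b}}{\Gamma_J(a)}\,e^{-2\pi(T,Y)}\,\Nm\Bigl(T-\frac{\partial_Y}{4\pi}\Bigr)^{m-k}\Nm(Y)^{-b},
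\]
where $\partial_Y$ is the gradient on $J\otimes\RR$. This holds for all $b$ by continuation. At $b=m-2k+5$ the derivative equals $\Nm(Y)^{-b}$ times a rational polynomial in $(\pi Y)^{-1}$. This polynomial has degree at most $3(m-k)$ and constant term $\Nm(T)^{m-k}$. Multiplying by $\chi(q)\mathcal C(m)$, we obtain the proposition.
\end{proof}

\subsection{Computation of $\lambda(E^*)$}

\begin{proposition}\label{zeta}
We have $\lambda(E^*(\chi,s))=c_4\langle f,f\rangle\,\cL(f,\chi,s)$.
\end{proposition}

It suffices to prove this for large $\operatorname{Re}s$. The computations of \S\ref{unfold} and \S\ref{good} are Pollack's \cite{Po} in the unramified case. We redo them because we need arbitrary sections and the exact dependence on $\chi$ and $s$.

\subsubsection{Unfolding}\label{unfold}

Fix $S_1\in\Sym_3(\QQ)$ with $\tr(T_0S_1)=1$. Put $\gamma_0=\bar n(\Omega)n(-S_1)$ and $U_0=\{n(S)\mid S\in\Sym_3,\ \tr(T_0S)=0\}$. By \eqref{Omega}, $\Omega S_1$ is an idempotent of rank one. The lower rows of $\gamma_0n(xS_1)$ are $A\,(x^{-1}\Omega\ \ 1)$, where $A=1+(x-1)\Omega S_1$ has reduced norm $x^2$. Together with \eqref{rel}, this gives at every place and for every section
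\begin{equation}\label{key}
\ff_v\bigl(\gamma_0\,n(xS_1)m(h)g\bigr)=\eta_v(x^{-2}\det h)\,\ff_v\bigl(\bar n(x^{-1}\Omega^h)g\bigr).
\end{equation}

\begin{lemma}\label{orbits}
The maximal isotropic subspaces $L\subset\BB^6$ with $L\cap\QQ^6=0$ form one $G(\QQ)$-orbit. It contains the subspace $L_0$ attached to $\gamma_0$, whose stabilizer is $Z_G(\QQ)t(\QQ^\times)U_0(\QQ)$.
\end{lemma}

\begin{proof}
Let $L$ be spanned by $(C\ D)$. Since $Ci+D$ is invertible, so is $Cx+D$ for some $x\in\QQ$. Hence we can move $L$ to the span of $(1\ X)$, and then arrange that $X=\Xi(h)$. The invertible $h$ give one orbit, under the Levi subgroup.

If $h$ has rank at most one, then $X$ is a quaternion multiple of a rational alternating matrix of degree $3$. So $X$ has a rational null vector, and $L\cap\QQ^6\ne0$.

If $h$ has rank two, we may assume that $X_{12}=0$. Then $X_{13}$ and $X_{32}$ are independent pure quaternions. For $C=\diag(0,0,1)$, the element $\bar n(C)$ replaces $X$ by $X-XCX$. This keeps $X_{13}$ and $X_{32}$, and changes $X_{12}$ to $-X_{13}X_{32}$. The three pure parts are now independent, so we are in the invertible case.

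Let $y$ be the first row of $\Omega$; its entries are independent over $\QQ$. Then $L_0=\BB y\oplus y^\perp$, where $y^\perp=\{z\mid zy^*=0\}$. Hence $L_0\cap\QQ^6=0$. Suppose that $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in G(\QQ)$ fixes $L_0$. Then $y^\perp C\subset\BB y$. Equality would force $C$ to be invertible, since no non-zero rational column is killed by $y$, and this contradicts $\dim y^\perp=2$. So the columns of $C$ lie in $y^*\BB$, whence $C=0$.

Now $yA=\beta y$ with $\beta\in\BB$. The three-dimensional $\QQ$-span of the entries of $y$ is thus a vector space over $\QQ(\beta)$. Therefore $\beta\in\QQ$ and $A$ is scalar. Finally, $n(S)$ fixes $L_0$ exactly when $\Omega S\Omega=0$.
\end{proof}

Suppose that $\mathcal V=L\cap\QQ^6\ne0$. The unipotent radical of the parabolic subgroup of $G$ fixing $\mathcal V$ is a normal subgroup of the stabilizer of $L$, and acts unipotently on $L$. Since $\Phi$ is cuspidal, the orbit of $L$ contributes nothing to $\lambda(E)$. Put
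\[
W_\Phi(g)=\int_{\Sym_3(\Ad/\QQ)}\Phi(n(S)g)\,\psi(-\tr T_0S)\,dS .
\]
The constant term of $\Phi$ along $U_0$ is $\sum_{x\in\QQ^\times}W_\Phi(t(x)g)$. Hence Lemma \ref{orbits} gives, for sufficiently divisible $R$,
\begin{equation}\label{unfolded}
\lambda(E)=b(R)^{-1}\int_{Z_GU_0(\Ad)\backslash G(\Ad)}\ff(\gamma_0g\iota)\,W_\Phi(g\omega_R)\,dg .
\end{equation}
Absolute convergence is checked in \S\ref{good}. The modulus character of the Siegel parabolic subgroup of $G$ takes the value $|\det h|^2$ at $m(h)$.

\subsubsection{The places not dividing $N$}\label{good}

Let $\ell\nmid N$ and $y=\eta_\ell(\ell)$. The rank one matrix $\Omega^h$ is $GL_3(\cO_\ell)$-equivalent to $\diag(\tau,0,0)$ for some $\tau\in\QQ_\ell^\times$. By \eqref{key},
\[
\ff_\ell(\gamma_0n(xS_1)m(h))=y^{\ord\det h-2\min(\ord x,\,\ord\tau)} .
\]
The integral of this against $\psi(x)\,dx$ is
\begin{equation}\label{unram}
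(1-y^2)\,y^{\ord\det h}\sum_{j=0}^{\ord\tau}(\ell y^2)^{-j}.
\end{equation}

The same formula settles convergence at the finite places, since every section is majorized by a spherical one. Write $h=\tau h_1$, so that $h_1$ is integral. The integral of $|\ff_\ell|$ over $x$, multiplied by $|\det h|^{-2}$, is of size $|\det h_1|^{\operatorname{Re}u-2}|\tau|^{\operatorname{Re}u-5}$. The function $W_\Phi$ is bounded. On its support $|\tau^3\det h_1|$ is bounded, and is at most $1$ for almost all $\ell$. So the sum over $\tau$ and $h_1$ converges for large $\operatorname{Re}s$.

The condition $j\le\ord\tau$ in \eqref{unram} says that $h=\ell^jh'$ with $\Omega^{h'}$ integral. By \eqref{translate} and \eqref{AIT}, the integral over the primes not dividing $N$ therefore replaces the coefficient $a(T_0)$ in $W_\Phi$ by
\begin{equation}\label{finite}
\frac1{L^{(N)}(2u,\overline\chi^2)}\sum_{d,h'}\frac{\overline\chi(d\det h')\,a(d\,T_0^{h'})}{d^s(\det h')^{s-k+3}}
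=\frac{a(T_0)\,L^{(N)}(s,f,\overline\chi)}{\mathcal D(s)} .
\end{equation}
The equality is Proposition \ref{Dirichlet}, twisted by $\overline\chi$.

At the real place, $W_\Phi$ is supported on $\nu>0$. Let $m(h)$ send $i1_3$ to $iY$, and put $v=\tr(T_0Y)=\tr\Omega^h$ and $z=x+iv$. The real component of $W_\Phi$ at $n(xS_1)m(h)$ is $\det(Y)^r\ee(z)$. By \eqref{key},
\[
\ff_\infty(\gamma_0n(xS_1)m(h)\iota)=\chi(-1)\det(Y)^u\,\overline z^{\,-k}|z|^{k-2u}.
\]
Put $a=s-k+3=u+r-2$. Integrating first over the $Y$ with given $v$, we find that the local integral is
\[
\chi(-1)\,\frac{\pi^{3/2}\Gamma(a)\Gamma(a-\frac12)\Gamma(a-1)}{(q/4)^a\,\Gamma(3a)}\int_{v>0}v^{3a-1}\,\overline z^{\,-k}|z|^{k-2u}\,\ee(z)\,dx\,dv .
\]
In polar coordinates the last integral becomes
\[
\frac{(-1)^r\Gamma(s)}{(2\pi)^s}\int_{-\pi/2}^{\pi/2}(\cos\vartheta)^{3a-1}e^{i(k-s)\vartheta}d\vartheta
=\frac{(-1)^r\Gamma(s)}{(2\pi)^s}\cdot\frac{2^{1-3a}\pi\,\Gamma(3a)}{\Gamma(a+2)\Gamma(2a-1)} .
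\]
By the duplication formula, the local integral equals
\begin{equation}\label{arch}
c_5\,\chi(-1)\,\pi^3(8q)^{k-s}(2\pi)^{-s}\,\frac{\Gamma(s)\Gamma(s-k+2)}{\Gamma(s-k+5)}
=c_6\,\chi(-1)\,\frac{L_\infty(s)}{\mathcal C(s)} .
\end{equation}

\subsubsection{The primes dividing $N$}\label{atp}

Fix $\ell\mid N$ and write $t=t(\ell)$, $b=b_\ell$, $z_i=z_{\ell,i}$, $\epsilon=\epsilon_\ell$. Let $g'\in G(\Ad)$ have trivial $\ell$-component, and put $W(g)=W_\Phi(g'g)$ for $g\in G(\QQ_\ell)$.

\begin{proposition}\label{local}
For all large $j$, uniformly in $g'$, we have
\[
\int_{Z_GU_0(\QQ_\ell)\backslash G(\QQ_\ell)}\ff_\ell(\gamma_0g)\,W(gwt^j)\,dg=C_\ell\,b^j\,\overline\chi_\ell(-q)\,\cE_\ell(\chi,s)\,W(1).
\]
The constant $C_\ell\in\QQ^\times$ depends only on the Haar measure.
\end{proposition}

\begin{proof}
Put $\cM=M_3(\ZZ_\ell)$, $\cK=GL_3(\ZZ_\ell)$ and $\kappa(h)=\eta(\det h)|\det h|^{-2}$. Let $\ell^n$ be the conductor of $\chi_\ell$.

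\smallskip
\emph{Step 1: reduction to $GL_3$.} For a Schwartz function $\varphi$ and $\delta\in GL_3(\QQ_\ell)$, put
\begin{gather*}
I(\varphi,\delta)=\int\ff_\varphi(\gamma_0g)\,W(gwt^jm(\delta))\,dg,\qquad
\Psi_\varphi(h)=\int_{\Sym_3(\QQ_\ell)}\varphi(S-\Xi(h))\,dS,\\
V(h)=\int_{\QQ_\ell}\eta(x)|x|^{-6}\psi(x)\,W\bigl(t(x)\bar n(-T_0)m(h)t^j\bigr)\,dx .
\end{gather*}
The function $V$ is right $\cK$-invariant. On the big cell we use the coordinates
\[
g=n(xS_1)\,m(xh)\,w\,n(T_0^h+S),\qquad dg=C_\ell\,|x^3\det h|^{-2}\,dx\,dh\,dS,
\]
where $dh$ gives $\cK$ volume $1$. By \eqref{key} and \eqref{rel},
\begin{align*}
\ff_\varphi(\gamma_0g)&=\eta(x\det h)\,\varphi(S-\Xi(h)),\\
W(gwt^jm(\delta))&=\psi(x)\,W\bigl(t(x)\bar n(-T_0)m(h\delta)t^j\,\bar n(-\ell^jS^\delta)\bigr).
\end{align*}
On the support of $\varphi$ the matrix $S$ is bounded. So $\bar n(-\ell^jS^\delta)$ fixes $\Phi$ once $j$ is large in terms of $\varphi$ and $\delta$. Then
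\begin{equation}\label{GL3}
I(\varphi,\delta)=C_\ell\int_{GL_3(\QQ_\ell)}\kappa(h)\,\Psi_\varphi(h)\,V(h\delta)\,dh .
\end{equation}
We write $I(\Psi)=\int\kappa\Psi V\,dh$. Every Schwartz function $\Psi$ on $M_3(\QQ_\ell)$ is of the form $\Psi_\varphi$. Only finitely many pairs $(\varphi,\delta)$ occur below, and we take $j$ large for all of them.

By Fourier inversion and \eqref{Xi},
\[
\Psi_{\varphi_\ell}=\overline\chi_\ell(-q)\,\Psi_0,\qquad \Psi_0(h)=\int_\cK\chi_\ell(\det h')\,\psi(\tr h'h)\,d^+h',
\]
where $d^+h'$ is the additive measure giving $\cM$ volume $1$. It remains to show that
\begin{equation}\label{goal}
I(\Psi_0)=b^j\,\cE_\ell(\chi,s)\,W(1).
\end{equation}

\smallskip
\emph{Step 2: the factor $\epsilon(z_0)$.} Since $\mathbf U\Phi=b\Phi$, we have $W(t(x))=b^{\ord x}W(1)$ if $\ord x\ge0$, and $W(t(x))=0$ otherwise. Also $\eta(\ell)\ell^5b=z_0$. Hence for $h\in\ell^{-n}\cK$ and $j>2n$,
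\begin{equation}\label{Tate}
V(h)=b^{j-n}W(1)\sum_{i\ge n-j}z_0^i\int_{\ZZ_\ell^\times}\chi_\ell(x)\psi(\ell^ix)\,dx
=b^{j-n}\chi_\ell(-1)\,\epsilon(z_0)\,W(1).
\end{equation}

\smallskip
\emph{Step 3: the case $n\ge1$.} By the evaluation of matrix Gauss sums (cf.\ \cite[\S6]{BS}), $\Psi_0$ is supported on $\ell^{-n}\cK$, and
\[\Psi_0(\ell^{-n}h)=\overline\chi_\ell(\det h)\,\chi_\ell(-1)\,\ell^{-6n}\cG(\chi_\ell)^3\qquad(h\in\cK).
\]
From $\beta_1\beta_2\beta_3=\ell^{3k-6}\beta_0$ we get $\kappa(\ell1_3)\,b=\ell^{-3}z_1z_2z_3$. Therefore \eqref{Tate} yields
\[
I(\Psi_0)=b^j\,\epsilon(z_0)\,\cG(\chi_\ell)^3(\ell^3z_1z_2z_3)^{-n}\,W(1),
\]
which is \eqref{goal}.

\smallskip
\emph{Step 4: the case $n=0$.} Now the support of $\Psi_0$ contains singular matrices, near which we have no formula for $V$. We use Hecke operators instead. For a right $\cK$-invariant function $\Psi$, put $(\mathbf T_\delta\Psi)(h)=\sum_{\delta'\in[\delta]}\Psi(h\delta')$. For $0\le i\le3$ put
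\[
\theta(\delta_i)=\ell^{-i(i-1)/2}\sigma_i(z_1,z_2,z_3),\qquad \theta(\delta_i^{-1})=\theta(\delta_{3-i})/\theta(\delta_3).
\]
We claim that
\begin{equation}\label{equiv}
I(\mathbf T_{\delta^{-1}}\one_\cM)=\theta(\delta)\,I(\one_\cM)\qquad\text{for }\delta=\delta_i^{\pm1}.
\end{equation}

Choose $\varphi$ with $\Psi_\varphi=\one_\cM$. The adjoint of $\mathbf T_\delta$ is $\mathbf T_{\delta^{-1}}$, so \eqref{GL3} gives
\[
C_\ell\,I(\mathbf T_{\delta^{-1}}\one_\cM)=\kappa(\delta)\sum_{\delta'\in[\delta]}I(\varphi,\delta').
\]
The right side is the integral $I(\varphi,1)$ with $\Phi$ replaced by $\Phi'=\kappa(\delta)\sum_{\delta'}m(\delta')\Phi$. The element $wt^j$ conjugates $n(\ell^{-2}\Sym_3(\ZZ_\ell))$ into $\bar n(\ell^{j-2}\Sym_3(\ZZ_\ell))$, which fixes $\ff_\varphi$ for large $j$. So the integral depends only on the average of $\Phi'$ over $n(\ell^{-2}\Sym_3(\ZZ_\ell))$.

This average is invariant under $t(\widehat\ZZ^\times)$. By strong approximation it is determined by the Fourier coefficients of $\Phi'$ at the matrices $T\in\ell^2\Lambda_3$. By \eqref{translate} and \eqref{refined}, these coefficients are $\theta(\delta)a(T)$. Thus $\Phi'$ and $\theta(\delta)\Phi$ have the same average, and \eqref{equiv} follows.

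M\"obius inversion on the subspaces of $\mathbb F_\ell^3$ gives
\[
\one_\cK(h)=\sum_{i=0}^3(-1)^i\ell^{i(i-1)/2}\sum_{\delta\in[\delta_i]}\one_\cM(\delta^{-1}h).
\]
Taking the transpose and the Fourier transform of this identity, we obtain respectively
\[
\one_\cK=\sum_{i=0}^3(-1)^i\ell^{i(i-1)/2}\,\mathbf T_{\delta_i^{-1}}\one_\cM,\qquad
\Psi_0=\sum_{i=0}^3(-1)^i\ell^{i(i-1)/2-3i}\,\mathbf T_{\delta_i}\one_\cM .
\]
By \eqref{equiv},
\[
I(\one_\cK)=\prod_{i=1}^3(1-z_i)\cdot I(\one_\cM),\qquad
I(\Psi_0)=\prod_{i=1}^3\bigl(1-(\ell z_i)^{-1}\bigr)\cdot I(\one_\cM).
\]
Finally $I(\one_\cK)=b^j\epsilon(z_0)W(1)$ by \eqref{Tate}, and $|z_i|<1$ for large $\operatorname{Re}s$. This proves \eqref{goal}.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{zeta}.}
In \eqref{unfolded} we integrate first over the primes dividing $N$, one at a time. By Proposition \ref{local} this cancels $b(R)^{-1}$ and produces the factor $\overline\chi(-q)\prod_{\ell\mid N}\cE_\ell(\chi,s)$. The other places contribute \eqref{finite} and \eqref{arch}. Multiplying by $\chi(q)\mathcal C(s)\mathcal D(s)$ and using $a(T_0)\ne0$, we obtain the proposition. \qed

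\subsection{Proof of the main theorem}

The first assertion of Theorem \ref{main} follows from Propositions \ref{FC} and \ref{zeta} and Lemma \ref{lambda}.

For the second, define a linear map $\phi\mapsto E_\phi$ on the $\overline\QQ$-span of the standard basis of $\cP$ by
\[
\chi_p(x)x^m\longmapsto c_0^{-1}E^*(\chi_0\chi_p,m).
\]
As in the $p$-adic theory of Siegel Eisenstein series (cf.\ \cite{CP}, \cite{KN}), we use the integrality of the Siegel series. Expanding the polynomials $P_\ell$ in Proposition \ref{FC}, we see that $c(E_\phi,S)$ is a finite sum $\sum_iA_i\phi(x_i)$. The $A_i$ are $p$-integral algebraic numbers, the $x_i$ lie in $\QQ\cap\ZZ_p^\times$, and neither depends on $\phi$. Hence
\begin{equation}\label{sup}
|c(E_\phi,S)|_p\le\sup_{x\in\ZZ_p^\times}|\phi(x)|_p\qquad\text{for all }S.
\end{equation}

Put $\lambda_1=c_0\lambda/(c_4\langle f,f\rangle)$ and $\mu(\phi)=\lambda_1(E_\phi)$. By Proposition \ref{zeta}, $\mu$ has the required values. It remains to find its order.

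Let $R$ be the least common multiple of $N/p$ and the conductor of $\chi_0$. The space $\cN(R^2p)$ is finite-dimensional, and by Lemma \ref{inj} its dual is spanned by the forms $c(\,\cdot\,,S)$. So there are finitely many matrices $S_i$ and algebraic numbers $B_i$ with
\[
\lambda_1(f')=\sum_iB_i\,c(f',S_i)\qquad(f'\in\cN(R^2p)).
\]
Let $\phi=\phi_{a,n,j}$. Then $E_\phi\in\cN(R^2p^{2n})$, and so $E_\phi|U(p)^{2n-1}\in\cN(R^2p)$. By Lemma \ref{lambda},
\[
\mu(\phi)=\alpha^{1-2n}\lambda_1\bigl(E_\phi|U(p)^{2n-1}\bigr)=\alpha^{1-2n}\sum_iB_i\,c(E_\phi,p^{2n-1}S_i).
\]
Since $\sup|\phi|_p=p^{-nj}$, the bound \eqref{sup} gives
\[
|\mu(\phi_{a,n,j})|_p\ll p^{n(2\ord_p\alpha-j)}.
\]
Here $\ord_p\alpha\ge0$, because the Fourier coefficients of $f$ have bounded denominators. Lemma \ref{dist} (1) completes the proof of Theorem \ref{main}. \qed

\section{Applications}

\subsection{Forms of level one}

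We prove the Theorem of the Introduction. Suppose first that the given Satake parameters belong to a refined eigenform $f$ of level $p$ as in Lemma \ref{refine}. The roots of $F$ at $p$ are the $\beta_i$ and the $p^{3k-6}/\beta_i$, and $\beta_0\beta_1\beta_2\beta_3=\alpha^2p^{3k-6}$. Hence
\[
\cE_p(\chi,s)\,L^{(p)}(s,f,\overline\chi)=e_p(\chi,s)\,L(s,F,\overline\chi).
\]
The ratio $\langle f,f\rangle/\langle F,F\rangle$ is algebraic by the result quoted in Lemma \ref{lambda}. So the assertion is Theorem \ref{main} with $N=p$. By Lemma \ref{refine} (2), this covers every choice with $2\ord_p\alpha<k-4$.

Now let $2\ord_p\alpha\ge k-4$. By Lemma \ref{refine} (1), the assertion holds for some choice of parameters, with root $\alpha'$ say. At characters of conductor $p^n>1$, the values prescribed for $\alpha$ are $(\alpha'/\alpha)^{2n}$ times those for $\alpha'$.

The values prescribed at the trivial character are also finite and algebraic. To see this, apply the first case at an odd prime $\ell$ with $e_\ell(1,m)\ne0$. Such a prime exists. Otherwise $\ell^{m-1}$ or $\ell^{3k-6-m}$ would be a root for every odd $\ell$, and by symmetry $\ell^{m-1}$ would be one. The Galois representation attached to the spinor lift of $F$ in \cite{CG}, twisted by a power of the cyclotomic character, would then have the eigenvalue $1$ at every element of the Zariski closure of its image. By Sen's theorem \cite{Se} this closure contains the Hodge--Tate cocharacter. So $m-1$ would be one of the weights
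\[
0,\ k-3,\ k-2,\ k-1,\ 2k-5,\ 2k-4,\ 2k-3,\ 3k-6 ,
\]
which forces $m=k$. For $m=k$, the functional equation of \cite{Po} and \cite{BD} gives $L_\infty(k)L(k,F)=L_\infty(2k-5)L(2k-5,F)$, and $m=2k-5$ has already been treated.

Thus the prescribed values define a linear form on $\cP$. By Lemma \ref{dist} (2) with $\gamma=(\alpha'/\alpha)^2$, it has order $2\ord_p\alpha$. By Lemma \ref{dist} (1), it extends to a distribution of that order. \qed

\subsection{Functional equation and denominators}

\begin{theorem}\label{FE}
For every refined eigenform $f$ and $k\le m\le2k-5$ we have
\[
\cL(f,\chi,m)=\cL(f,\overline\chi,3k-5-m).
\]
\end{theorem}

\begin{proof}
By \eqref{SFE}, each term in Proposition \ref{FC} is unchanged when $(\chi,m)$ is replaced by $(\overline\chi,3k-5-m)$. So $E^*(\chi,m)=E^*(\overline\chi,3k-5-m)$ by Lemma \ref{inj}. Now apply Proposition \ref{zeta}.
\end{proof}

The two sides of part (1) of the Corollary are distributions of order $2\ord_p\alpha$. They agree on $\cP$ by Theorem \ref{FE}, so they are equal by uniqueness. For part (2), the function $\chi(x)x^m$ is a combination of the $\phi_{a,n,j}$ with $p$-integral coefficients. Hence $|\int\chi(x)x^m\,d\mu|_p\ll|\alpha|_p^{-2n}$, and this is the assertion.

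\subsection{An example}

Let $F$ be Miyawaki's form of weight $12$. Let $\Delta$ and $g$ be the normalized elliptic cusp forms of level one and weights $12$ and $20$. By \cite{He},
\[
L(s,F)=L(s-9,\Delta)\,L(s-10,\Delta)\,L(s,\Delta\times g).
\]
Let $\alpha_\Delta$ and $\alpha_g$ be the roots of smaller valuation of the Hecke polynomials at $p$, and take $\alpha=\alpha_\Delta\alpha_g$. The $p$-th coefficients give the following orders.
\begin{center}
\begin{tabular}{c|ccc}
$p$&$a_p(\Delta)$&$a_p(g)$&$2\ord_p\alpha$\\ \hline
$3$&$252$&$50652$&$10$\\
$5$&$4830$&$-2377410$&$4$\\
$7$&$-16744$&$-16917544$&$6$
\end{tabular}
\end{center}
None of these primes is ordinary. Since $k-4=8$, the distribution is unique for $p=5$ and $p=7$. The four numbers $\beta_i$ are
\[
\alpha_g\alpha_\Delta,\qquad \alpha_g\,p^{11}\alpha_\Delta^{-1},\qquad p^9\alpha_\Delta,\qquad p^{10}\alpha_\Delta .
\]
So $e_p(\chi,m)$ is the product of the usual interpolation factors of $L(s,\Delta\times g)$, $L(s-9,\Delta)$ and $L(s-10,\Delta)$, as the factorization requires.

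\end{document}
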